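# Profinite rigidity of irreducible hyperbolic free-by-cyclic groups, and of words in free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the mapping torus of an irreducible atoroidal automorphism of a free group. We prove that every isomorphism from $\hat G$ to the profinite completion of a free-by-cyclic group comes, up to conjugation, from an isomorphism of the discrete groups. The main tool reconstructs a free group inside its profinite completion from the linear equations satisfied by curves in finite covers. The same tool shows that two words inducing the same measure on every finite group are automorphic.

## 1. Introduction

A *free-by-cyclic* group is a group $F\rtimes_\phi\mathbb Z$ with $F$ free of finite rank. Bridson and Reid [BR] asked whether these groups are distinguished from one another by their finite quotients. Nyberg-Brodda [NB] recently gave counterexamples, which contain $\mathbb Z^2$ and have reducible monodromy. The central remaining case is that of irreducible atoroidal monodromy, the analogue of a pseudo-Anosov map. The best previous results I know are the following.

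- Rigidity within the class holds when $F$ has rank two [BRW], and when the group has non-trivial centre [BP]. None of these groups is non-elementary hyperbolic.
- Hughes and Kudlinska [HK] proved that an irreducible free-by-cyclic group **with $b_1=1$** is determined **up to finitely many possibilities** among irreducible ones. They obtained a similar finiteness result for conjugacy in $\mathrm{Out}(\hat F)$.
- Andrew, Hillen, Lyman and Pfaff [AHLP] gave a hyperbolic example that is rigid within the class.
- For general $b_1$, even the integrality of the induced map on homology was known only conditionally [Reg, Corollary 4.5].

We settle this case, with no hypothesis on $b_1$.

**Theorem A.** *Let $G=F\rtimes_\phi\mathbb Z$ with $\phi$ irreducible and atoroidal, and let $G'$ be any free-by-cyclic group. For every isomorphism $\alpha:\hat G\to\hat G'$, the subgroup $\alpha(G)$ is conjugate to $G'$. Consequently:*

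1. *$G$ is profinitely rigid among free-by-cyclic groups;*
2. *the map $\mathrm{Out}(G)\to\mathrm{Out}(\hat G)$ is an isomorphism;*
3. *an element of $\mathrm{Out}(F)$ that is conjugate to $\phi$ in $\mathrm{Out}(\hat F)$ is conjugate to $\phi$ in $\mathrm{Out}(F)$.*

In particular, irreducibility is a profinite invariant of hyperbolic free-by-cyclic groups, as expected in [HK, Question 1.3]. We make no rigidity claim for reducible monodromy.

Theorem A rests on the following result. Rigid pairs are defined in §2.

**Theorem B.** *Let $F,F'$ be free groups of finite rank, and let $w_1,\dots,w_r\in F$ define a rigid pair. If an isomorphism $\alpha:\hat F\to\hat F'$ takes each $w_i$ to a conjugate of an element of $F'$, then $\alpha(F)$ is conjugate to $F'$.*

As a by-product we prove the word-measure conjecture of Amit–Vishne, Shalev and Puder–Parzanchevski.

**Theorem C.** *Two elements of $F$ in the same $\mathrm{Aut}(\hat F)$-orbit are in the same $\mathrm{Aut}(F)$-orbit. Equivalently [HMP, Theorem 2.2], two words inducing the same measure on every finite group are automorphic.*

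This was known for primitive words [PP], commutators of basis elements [HMP], surface words [Wi2], partial surface words [AF], and powers of these. See also [JSZ].

**Method.** Ascari and Fruchter [AF] study *$\partial$-equations*, the linear relations among elevations of curves in the homology of finite covers. Their key idea is that a rigid pair has enough such equations to imitate branching, because an elevation can be discarded without losing one-endedness [Wi1]. They use this to prescribe torsion.

We use the same freedom to prescribe the coefficients of a $\partial$-equation on any finite set of *profinite* elevations. The only obstructions come from translates of the discrete group (Theorem 7), so the equations locate that group inside its completion.

To deduce Theorem A, we match periodic orbits and move one of them into a virtual fibre. The use of periodic orbits and virtual fibrations is modelled on the three-manifold results [Liu, Lat] and on [HK].

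## 2. Quoted results

Bars denote closures in the profinite completion. We use M. Hall's theorem that a finitely generated subgroup of a free group is a free factor of a finite-index subgroup.

Let $\Gamma$ be a free group of finite rank or a hyperbolic free-by-cyclic group. It is virtually compact special, and hence virtually RFRS [HW, Ag]. The following hold.

- **(S1)** $\Gamma$ is conjugacy separable [MZ].
- **(S2)** Finite products of cosets of cyclic subgroups are closed in the profinite topology [RZ, Mi].
- **(S3)** The closures of finitely many pairwise non-conjugate maximal cyclic subgroups form a malnormal family in $\hat\Gamma$ [WZ].

A *pair* $(F,\mathcal W)$ is a free group with a finite non-empty family $\mathcal W=\{C_i\}$ of pairwise non-conjugate maximal cyclic subgroups. Non-trivial elements define a pair through the maximal cyclic subgroups containing them. The *lines* of the pair are the elements of $L=\bigsqcup F/C_i$. Each line has an axis in a Cayley tree $T$ of $F$.

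The *decomposition space* is the quotient of $\partial T$ that identifies the two ends of each line. A pair with $F$ non-cyclic is:

- *one-ended* if there is no non-trivial splitting $F=A_1*A_2$ with each $C_i$ conjugate into a factor;
- a *surface pair* if it comes from a compact surface and all its boundary curves;
- *rigid* if its decomposition space stays connected after deleting any set of at most two points.

A rigid pair has no splitting over a trivial or cyclic group relative to $\mathcal W$. The converse holds in rank at least three [Ca]. We also need Cashen's relative JSJ theorem [Ca].

**(J)** If $(F,\mathcal W)$ is one-ended, then $F$ acts cocompactly on a bipartite tree $J$, with cyclic and non-cyclic vertices, such that:

- Cyclic vertices have distinct maximal cyclic stabilizers, and these include the $C_i$. We attach each line as a half-edge to the cyclic vertex with the same stabilizer.
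- The edges at a non-cyclic vertex $v$ are the lines of a pair $(F_v,\mathcal W_v)$, which is rigid or a surface pair.
- Counting half-edges, cyclic vertices have valence at least two. No cyclic vertex of valence two joins two surface vertices.

To put the theorem in this form, add a cyclic vertex for each $C_i$ that lacks one, and merge surfaces joined by a valence-two vertex.

## 3. The module of $\partial$-equations

Put $k=\mathbb F_2$, and identify finite subsets of a set $S$ with elements of $k[S]$. For an edge $e$ of $T$, let $L_e$ be the finite set of lines through $e$.

A *cut* is a set $\partial\varphi=\sum_e\varphi(e)L_e$, where $\varphi$ is a finitely supported 1-cochain on $T$. Equivalently, it is the set of lines with exactly one end in some clopen subset of $\partial T$. Define the finitely presented $kF$-module
$$N=k[L]/\{\text{cuts}\}.$$

A *cycle* is a linear functional on $N$, that is, a function $L\to k$ summing to zero on each $L_e$. It is *periodic* if it is invariant under a finite-index subgroup.

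If $K\trianglelefteq F$ has finite index, then $K\backslash L$ is the set of elevations of $\mathcal W$ to $K$. A function $z$ on $K\backslash L$ is a cycle exactly when
$$\sum_{\ell\in K\backslash L}z(\ell)\,\ell=0\quad\text{in }H_1(K;k).\tag{1}$$
Thus periodic cycles are the $\partial$-equations modulo 2.

Let $\hat N$ be the dual of the space of periodic cycles. It is a profinite $\hat F$-module. Each point $\ell$ of $\hat L=\bigsqcup\hat F/\bar C_i$ has a class $[\ell]\in\hat N$, given by evaluation.

An *isomorphism of completed pairs* is an isomorphism $\alpha:\hat F\to\hat F'$ matching the conjugacy classes of the $\bar C_i$ with those of the $\bar C_i'$. By (1), it induces compatible equivariant isomorphisms $\hat L\to\hat L'$ and $\hat N\to\hat N'$, also written $\alpha$.

**Lemma 1.** *Every non-zero element $u$ of a finitely presented $kF$-module $M$ is detected by a functional invariant under a finite-index subgroup. In particular, $N$ embeds in $\hat N$.*

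*Proof.* This is Hall's argument. Choose $r$ so that $u$ and the relators involve only words of length at most $r$ applied to the generators. Let $U\subset M$ be the finite space spanned by all such translates of the generators.

For each basis letter $a$ of $F$, extend the isomorphism $a:U\cap a^{-1}U\to aU\cap U$ to an automorphism of $U$. This makes $U$ a finite module in which words of length at most $r$ act on the generators as they do in $M$. So there is a homomorphism $M\to U$ sending $u$ to $u$. ∎

**Lemma 2.** *Let the pair be one-ended. Suppose that $L_1\subset L$ and that $S\cap L_1$ is a cut for every cut $S$. Then $L_1$ is empty or equal to $L$.*

*Proof.* The Whitehead graph at a vertex $v\in T$ has the edges at $v$ as vertices and the lines through $v$ as edges. By Whitehead's lemma (see [CM]), we may choose the basis so that this graph is connected and has no cut vertex.

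The indicator function of a simple circuit in this graph extends to a cycle. Indeed, on crossing an edge $e$ of $T$, an even number of lines through $e$ have value 1. They can be joined in pairs in the next Whitehead graph minus $e$, which is connected.

If $z$ is a cycle, so is $z\cdot1_{L_1}$. Hence each simple circuit lies in $L_1$ or misses it. Any two lines through $v$ lie on a common simple circuit, and adjacent vertices of $T$ share a line. ∎

**Lemma 3.** *Let $\alpha$ be an isomorphism of completed pairs. Let $A$ be a free factor of $F$ containing all the $C_i$, such that $(A,\mathcal W)$ is one-ended or $A$ is cyclic. Suppose $F'=A_1*A_2$, with each $C_i'$ contained in a factor. Let*
$$\pi:\hat L'\to\hat F'/\bar A_1\sqcup\hat F'/\bar A_2$$
*be the natural map. Then $\pi\alpha$ is constant on the lines of $A$. In particular, $\alpha(A)$ fixes its value.*

*Proof.* In a basis adapted to the splitting, $\pi$ is constant on each $L'_e$. So multiplying a periodic cycle by a continuous function of $\pi$ gives a periodic cycle. It follows that if a finite subset of $\hat L'$ has class zero, so does its intersection with each fibre of $\pi$.

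A set of lines of $A$ is a cut for $A$ exactly when it is a cut for $F$. Now apply Lemmas 1 and 2. If $A$ is cyclic, it has only one line. ∎

Let $V_e\subset N$ be the span of $L_e$. The next lemma is a linear version of the bounded-width arguments of [CM].

**Lemma 4.** *Let the pair be rigid.*

*(a) Every non-empty cut has at least three elements.*

*(b) There is $D$ with the following property. If $0\ne u\in V_e$ for all edges $e$ of a segment of length $D$, then $u=[y]$ for a line $y$ containing an edge of that segment.*

*Proof.* A non-empty cut separates the decomposition space, which gives (a).

For (b), orient the segment. There are finitely many orbits of pairs consisting of an oriented edge $e$ and an element of $V_e$. So for large $D$ the segment contains coherently oriented edges $e$ and $ge$, with $g\ne1$ and $gu=u$. The axis of $g$ contains $e$.

Write $u=[S]$ with $S\subset L_e$, and write $S+gS=\partial\varphi$. The locally finite sums
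$$\sum_{n\in\mathbb Z}g^n\varphi,\qquad\sum_{n\ge0}g^n\varphi$$
are coboundaries of functions $h$ and $h_+$ on the vertices of $T$. These extend to locally constant functions on $\partial T\setminus\{g^{\pm\infty}\}$ and on $\partial T\setminus\{g^{+\infty}\}$ respectively.

Let $\ell$ be a line other than the axis of $g$. The sums telescope on $\ell$. So $h$ takes equal values at the two ends of $\ell$, while $h_+$ takes different values exactly when $\ell\in S$.

By rigidity, $h$ is constant on $\partial T\setminus\{g^{\pm\infty}\}$. Since $h_+-h$ is constant near $g^{+\infty}$, the function $h_+$ extends continuously to $\partial T$. The resulting cut agrees with $S$, except possibly on the axis of $g$. As $u\ne0$, that axis is a line with class $u$. ∎

Say that a partially defined function $f:Q\to k$ *respects* a finite set $S$ if

- $|S\setminus Q|\neq1$, and
- $\sum_Sf=0$ in the case $S\subset Q$.

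If $f$ respects all cuts, then it extends linearly to the span of $Q$, and no line outside $Q$ lies in that span. The next lemma is our form of the principle that sparse families of elevations can be discarded.

**Lemma 5.** *For a rigid pair and $m\ge1$, there is a finite set $B\subset L$ with the following property. Suppose $Q\subset L$ meets every translate of $B$ in at most $m$ lines, and $f:Q\to k$ respects every cut contained in a translate of $B$. Then $f$ respects every cut.*

*Proof.* Let $B$ be the set of lines meeting a fixed ball of radius $2mD$. Let $S$ be a smallest cut that is not respected. Choose $y_0\in S$ with $S\setminus\{y_0\}\subset Q$, and hang $T$ from an end $\xi$ of $y_0$.

Every other line of $S$ has a top vertex, the one nearest to $\xi$. Such lines exist by Lemma 4(a). Let $p$ be a lowest such top vertex, and let $e_1,e_2,\dots$ be the ray from $p$ to $\xi$. Let $S_j$ be the set of lines of $S$ lying entirely below $e_j$.

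The sets $S_j$ are non-empty, increasing and contained in $Q$. Their top vertices lie within $2j$ of $p$, so $|S_j|\le m$ for $j\le mD$. Hence $S_j$ is constant on $D$ consecutive indices in this range. Moreover $[S_j]\in V_{e_j}$: write $S=\partial\varphi$ and restrict $\varphi$ to the edges below $e_j$.

By Lemma 4(b), for those indices there is a cut $S'$ equal to $S_j$ or to $S_j\sqcup\{y\}$, contained in a translate of $B$. By Lemma 4(a), $|S_j|\ge2$. Since $f$ respects $S'$, we have $S'\subset Q$ and $\sum_{S'}f=0$. Then $S+S'$ is a smaller cut that is not respected, a contradiction. ∎

## 4. Finite relations in $\hat N$

Let $(F,\mathcal W)$ be one-ended. Form a tree $Y$ from $J$ by adding an *edge node* at the midpoint of each edge and at the free end of each half-edge. The latter nodes are identified with $L$.

The module $N$ is generated by the edge nodes, subject to the following relations:

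- at a rigid vertex, the cuts of its pair;
- at a surface vertex, any two adjacent edge nodes are equal;
- at a cyclic vertex, the adjacent edge nodes sum to zero.

To see this, note that the cuts of a pair form the image of $H^1(F;kF)=H^1_c(T;k)$ in $k[L]$. For a surface pair they are the even subsets, as a ribbon-graph spine shows. So the displayed relations present the cokernel of
$$\bigoplus_{v\in J}H^1(F_v;kF_v)\to k[\text{edges of }J]\oplus k[L].$$
By Mayer–Vietoris, the first component of this map is onto, with kernel $H^1(F;kF)$. The cokernel is therefore $N$.

Call the rigid vertices and the cyclic vertices of valence at least three *blocks*. Call the components of $Y\setminus\{\text{blocks}\}$ *wires*, and let $X$ be the set of wires. All edge nodes in one wire have the same class, so
$$N=k[X]/\langle\text{relations at blocks}\rangle.$$
Every non-empty block relation has at least three elements.

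By (J), each wire $x$ has a central vertex with stabilizer $F_x$. It is a surface vertex, a cyclic vertex or an edge node. Contracting the wires gives a bipartite tree $Z$ of blocks and wires.

Put $\Lambda_y=F_y$ if $y\in Y$ is a rigid vertex, and $\Lambda_y=\bar F_y$ otherwise. Define a graph $\mathcal Y\supset Y$ with vertex set $\bigsqcup\hat F/\Lambda_y$, the union being over orbit representatives. Its edges are the $\hat F$-translates of edges of $Y$. We regard $\mathcal Y$ as an abstract graph. Its edge stabilizers are abelian, and **its rigid vertex groups have not been completed**.

We use the following observation twice.

**(G)** Let $F$ act cocompactly on a tree, and let $K_1\trianglelefteq F$ have finite index. Then $K_1$ contains finite-index normal subgroups of $F$ that have the same vertex stabilizers as $K_1$ and whose quotient graphs have arbitrarily large girth.

Indeed, pull back deep characteristic subgroups of the fundamental group of the quotient graph of $K_1$.

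**Lemma 6.** *The graph $\mathcal Y$ is a forest.*

*Proof.* First complete the rigid vertex groups as well. An embedded circuit in the resulting graph would embed in $K\backslash Y$ for every sufficiently small $K$, contradicting (G).

So an embedded circuit in $\mathcal Y$ must, after translation, alternate between edge nodes and vertices of $\bar F_b/F_b$, for a single rigid vertex $b$. Following the circuit gives an equation
$$u_1^{\lambda_1}\cdots u_n^{\lambda_n}=w\in F_b.$$
Here $\lambda_i\in\hat{\mathbb Z}\setminus\mathbb Z$, the $u_i$ generate stabilizers of lines of $b$, and consecutive lines are distinct.

By (S2), for every $q$ the same equation holds with integer exponents $m_i\equiv\lambda_i\pmod{q!}$. All the $|m_i|$ tend to infinity with $q$. Since consecutive $u_i$ do not commute, this contradicts Baumslag's big powers lemma [Ba]. ∎

Contracting wires turns $\mathcal Y$ into a bipartite forest whose set of wires is $\hat X=\bigsqcup\hat F/\bar F_x$. Each of its blocks carries the translated block relations.

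**Theorem 7.** *The kernel of $k[\hat X]\to\hat N$ is spanned by the block relations.*

*Proof.* Block relations clearly lie in the kernel. Let $S_0\subset\hat X$ be a finite set outside their span. Choose $f:\hat X\to k$ that sums to zero on every block relation and to 1 on $S_0$. We construct a periodic cycle agreeing with $f$ on $S_0$.

*Step 1: enlarge $S_0$.* Take the convex hull of $S_0$ in each component of the bipartite forest. At each block of this hull, add every adjacent wire that lies in the span, modulo that block's relations, of the adjacent wires of the hull. Let $P$ be the resulting set of wires.

The set $P$ is finite, because $k$ is finite and no block relation has two elements. A block outside the hull has at most one neighbour in $P$. Hence $f|_P$ respects every block relation. Put $m=|P|$.

*Step 2: choose a cover.* Choose representatives $b$ for the $F$-orbits of blocks of $Z$. If $b$ is cyclic, let $B_b$ be the set of its neighbours. If $b$ is rigid, let $B_b$ be given by Lemma 5. We find a finite-index subgroup $K\trianglelefteq F$ such that:

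(i) $P$ and each $B_b$ inject into $\bar K\backslash\hat X$;

(ii) if $S\subset B_b$, $|S|\ge2$, $g\in F$ and $gS\subset\bar KP$, then $\kappa gS\subset P$ for some $\kappa\in\bar K$.

Condition (i) holds for all small $K$. There are only finitely many maps $\pi:S\to P$ with $S\subset B_b$. So by compactness, all small $K$ also satisfy:

(iii) if $gx\in\bar K\pi(x)$ for all $x\in S$, then some $h\in\hat F$ satisfies $hx=\pi(x)$ for all $x\in S$.

Take a normal subgroup $K_0$ this small. By Hall's theorem and the Kurosh theorem, we may also assume the following. For any two distinct lines in a rigid $B_b$, with stabilizers $C,C'\le F_b$, the generators of $C\cap K_0$ and $C'\cap K_0$ are part of a basis of $K_0$.

Put $n=[F:K_0]$ and $K_1=[K_0,K_0]K_0^n$. Every subgroup of prime order in the image of $C$ in $F/K_1$ lies in the image of $C\cap K_0$, and likewise for $C'$. So the images of $C$ and $C'$ intersect trivially. Now use (G) to choose $K\le K_1$ such that $K\backslash Z$ has girth greater than four.

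To verify (ii), take $h$ from (iii), and let $a$ be the image of $h^{-1}g$ in $F/K$. Then $a$ fixes the image of each element of $S$ in $K\backslash Z$. By the girth condition, it also fixes the edges joining these images to the image of $b$.

- If $b$ is rigid, the choice of $K_1$ gives $a=1$, because $K\cap F_b=K_1\cap F_b$.
- If $b$ is cyclic, then $a$ is represented by an element of $F_b$. This element fixes $S$ pointwise, by (i).

In either case we can alter $h$ so that $h\in\bar Kg$, without changing its effect on $S$. This proves (ii).

*Step 3: extend.* Put $Q=X\cap\bar KP$. Let $f_K:Q\to k$ be the $K$-invariant function determined by $f|_P$.

Let $S\subset B_b$ be a non-empty relation, and let $g\in F$ satisfy $|gS\setminus Q|\le1$. By (ii), some $\kappa\in\bar K$ moves $gS\cap Q$ into $P$. Since $f|_P$ respects $\kappa gS$, we get $gS\subset Q$ and $\sum_{gS}f_K=0$.

By (i), each translate of $B_b$ meets $Q$ in at most $m$ wires. Lemma 5 now shows that $f_K$ respects every block relation of $Z$.

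Extend $f_K$ outwards through the tree $Z$, starting at a wire of $Q$. On entering a block, at most one of its neighbours outside $Q$ has been assigned a value. That neighbour is not in the span of the neighbours in $Q$, so the extension continues. We obtain a cycle extending $f_K$.

Consequently $(0,1)$ is non-zero in the finitely presented $kK$-module
$$(N\oplus k)/\langle([x],f_K(x)):x\in Q\rangle.$$
Lemma 1 gives a periodic cycle extending $f_K$. Since $Q$ is dense in $\bar KP$, this cycle agrees with $f$ on $P$. ∎

Thus the span of $\hat X$ in $\hat N$ is a direct sum over the components of $\mathcal Y$. Extending functionals through the forest also shows that wires have non-zero classes, and that distinct neighbours of a block have distinct classes.

**Lemma 8.** *A subgroup of $\hat F$ that fixes a non-zero vector $u$ in the summand of a component of $\mathcal Y$ fixes a vertex of that component.*

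*Proof.* The subgroup preserves the component. Write $u=[S]$, with $S$ contained in a finite subtree $Z_0$ of the bipartite forest. If $gu=u$, then $S+gS$ is a sum of block relations.

Suppose a wire $x$ lies strictly between $Z_0$ and $gZ_0$. Keeping only the relations on the $Z_0$ side of $x$ gives $u=[x]$. Two neighbours of one block cannot both have this property, so $d(Z_0,gZ_0)\le4$. The subgroup has a bounded orbit, and therefore fixes a block or the centre of a wire. ∎

## 5. Proofs of Theorems B and C

Let $\mathcal Y_0$ be the component of $\mathcal Y$ containing $Y$, and let $\Lambda$ be its stabilizer. Then $\mathcal Y_0=\Lambda Y$, and $\Lambda$ is generated by $F$ and the groups $\bar F_x$ with $x\in X$. We write $\Lambda_v$ for the stabilizer of any vertex $v\in\mathcal Y_0$.

**Proposition 9.** *Let $\alpha$ be an isomorphism of completed one-ended pairs. After composing with a conjugation, $\alpha(\Lambda)=\Lambda'$. Moreover, there is a type-preserving bijection $v\mapsto v'$ between the rigid, surface and cyclic vertices of $\mathcal Y_0$ and those of $\mathcal Y_0'$, such that $\alpha(\Lambda_v)=\Lambda'_{v'}$.*

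*Proof.* By Theorem 7 and Lemmas 1 and 2, $\alpha(L)$ lies in a single component of $\mathcal Y'$. Conjugate so that this component is $\mathcal Y'_0$. Then $\alpha(F)\le\Lambda'$.

For $x\in X$, the group $\alpha(\bar F_x)$ fixes the non-zero vector $\alpha[x]$, which lies in the span of $\alpha(L)$. By Lemma 8 it fixes a vertex of $\mathcal Y_0'$. Hence $\alpha(\Lambda)\le\Lambda'$.

Apply the same argument to $\alpha^{-1}$. It takes all lines of $\mathcal Y_0'$ into one component, which contains $L$. Thus $\alpha(\Lambda)=\Lambda'$.

We have shown that the surface groups and edge groups of $J$ are elliptic in $\mathcal Y'_0$. A rigid vertex group acts on this tree with trivial or cyclic edge stabilizers, and its peripheral subgroups are elliptic. So it is elliptic too.

Edge stabilizers are abelian, so a non-abelian elliptic subgroup fixes a unique vertex. By symmetry we get the required bijection on rigid and surface vertices. It preserves type, because rigid vertex groups are countable and completed surface groups are not.

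A cyclic vertex carrying a half-edge is matched by hypothesis. Any other cyclic vertex $c\in J$ has two non-cyclic neighbours $v_1,v_2$, both fixed by a finite-index subgroup of $F_c$. The image of that subgroup fixes the path from $v_1'$ to $v_2'$. It therefore fixes an edge node, and the unique cyclic vertex $c'$ adjacent to that node. Taking centralizers and using (S3) gives $\alpha(\Lambda_c)=\Lambda'_{c'}$. Symmetry finishes the proof. ∎

**Proof of Theorem B.** By (S3), $\alpha$ is an isomorphism of completed pairs for some $\mathcal W'$. By Lemma 3, $(F',\mathcal W')$ is one-ended.

The tree $J$ of the rigid pair has a rigid vertex with group $F$. By Proposition 9, a conjugate of $\alpha(F)$ is a finitely generated subgroup of $F'$. This subgroup is dense in $\hat F'$, so it equals $F'$ by Hall's theorem. ∎

**Proof of Theorem C.** Let $\alpha(w)=w'\ne1$. Let $A$ and $A'$ be the smallest free factors containing $w$ and $w'$. Lemma 3, applied in both directions, gives $\alpha(\bar A)=\bar A'$. So $A$ and $A'$ have equal rank, and it suffices to find an isomorphism $A\to A'$ taking $w$ to a conjugate of $w'$. The cyclic case is immediate, so we may assume that both pairs are one-ended and apply Proposition 9.

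By (S3), a non-trivial element fixes at most one cyclic vertex. Hence a non-cyclic vertex $v$ and a cyclic vertex $c$ share an edge node exactly when $\Lambda_v\cap\Lambda_c\ne1$. So $\alpha$ induces an isomorphism of the quotient graphs of $J$ and $J'$. It preserves the index of each edge group in its cyclic vertex group, since this is the index of $\overline{\Lambda_v\cap\Lambda_c}$ in $\Lambda_c$.

Choose generators $u_c$ and $u_{c'}$ of the cyclic vertex groups. Then $\alpha(u_c)$ is conjugate to $u_{c'}^{\mu_c}$ for a unique $\mu_c\in\hat{\mathbb Z}^\times$. Generate each edge group by a positive power $b_e$ of the appropriate $u_c$. At each non-cyclic vertex we obtain an isomorphism $\Lambda_v\to\Lambda'_{v'}$ that takes each $b_e$ to a $\Lambda'_{v'}$-conjugate of $b_{e'}^{\mu_c}$.

We claim that every $\mu_c$ is $\pm1$. This holds at the vertex containing $w$, because $\alpha(w)=w'$. It holds next to a rigid vertex, because the isomorphism there is discrete. By connectedness, it remains to show that the exponents around a surface vertex agree up to sign.

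Pass to the orientation cover of the surface, or keep the surface if it is orientable. Its boundary classes satisfy a relation with coefficients $\pm1$. So the boundary classes of the corresponding cover on the other side satisfy a relation over $\hat{\mathbb Z}$ with coefficients $\pm\mu_c$. That cover must be orientable, and the relation must be a multiple of its fundamental relation. This proves the claim.

Invert some of the $u_{c'}$ so that every $\mu_c$ equals 1. Corresponding surfaces have the same number of boundary curves and the same first homology modulo boundary classes, so they are homeomorphic. In the orientable case, their oriented boundary curves also satisfy the same relation. By the classification of surfaces, there is in either case a homeomorphism matching the oriented curves $b_e$ and $b_{e'}$.

We now have isomorphisms of all the discrete vertex groups that commute with the edge maps up to conjugation. They assemble into an isomorphism of fundamental groups taking each $u_c$ to a conjugate of $u_{c'}$. It takes $w$ to a conjugate of $w'$. ∎

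## 6. An integrality lemma

Let $H$ and $H'$ be free abelian groups of rank $d$, with character tori $\mathbb T$ and $\mathbb T'$. Let $A:\hat H\to\hat H'$ be an isomorphism.

A character $x:H\to\bar{\mathbb Z}_p^\times$ extends continuously to $\hat H$, and so defines a character $x'=x\circ A^{-1}$ of $H'$. For a Laurent polynomial $P$, let $W(P)\subset H\otimes\mathbb Q$ be the span of the differences of its exponents.

**Lemma 10.** *Let $P\in\bar{\mathbb Q}[H]$ be irreducible with $\dim W(P)\ge2$, and let $0\ne P'\in\bar{\mathbb Q}[H']$. Suppose that, for every embedding $\bar{\mathbb Q}\subset\bar{\mathbb Q}_p$ and every character $x$ as above, $P(x)=0$ implies $P'(x')=0$. Then $A(W(P)\cap H)\subset H'$.*

*Proof.* Write $W=W(P)$ and $V=\{P=0\}$. The hypersurface $V$ is not a coset of a subtorus. The space $W$ consists of the rational characters that are trivial on the connected stabilizer of $V$.

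Choose $p$ so that $P$ reduces to an absolutely irreducible polynomial with the same support. Let $A_p$ be the $p$-component of $A$.

*The $p$-component.* Let $x\in V$ be a smooth point with unit coordinates. Near $x$, the map $y\mapsto y'$ is linear in logarithmic coordinates, and is given by $A_p^{-1}$. Let $Z\subset\mathbb T\times\mathbb T'$ be the Zariski closure of its graph over the germ of $V$. Let $S$ be the smallest coset of a subtorus containing $Z$.

Ax's theorem [Ax] concerns $\mathbb Q$-linearly independent power series $t_1,\dots,t_n$ without constant term. It says that the $t_i$ and the $e^{t_i}$ together have transcendence degree at least $n$ plus the rank of the Jacobian of the $t_i$.

Apply it to the normalized logarithms of a basis of characters of $S$. These logarithms have transcendence degree at most $d$, and the Jacobian has rank $d-1$. Therefore
$$\dim Z+d\ge\dim S+d-1.$$

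The closure $V'$ of the image of $Z$ in $\mathbb T'$ is a component of $\{P'=0\}$. It is not a coset. Otherwise the germ of $V$ would be a hyperplane in logarithmic coordinates, and its Zariski closure $V$ would be a coset.

It follows that $S$ surjects onto both tori. By the inequality, $Z$ is a hypersurface in $S$, and it is a component of the preimage of $V$ and of the preimage of $V'$. Comparing connected stabilizers, $W$ and the corresponding space for $V'$ pull back to the same space of rational characters of $S$.

Hence, for $h\in W\cap H$, there are $m\ge1$ and $h'\in H'$ such that $y(mh)/y'(h')$ is constant on the germ. The germ lies in no logarithmic hyperplane, so $A_p(mh)=h'$. Thus $A_p$ restricts to a homomorphism $B:W_0\to H'$ on some finite-index subgroup $W_0\le W\cap H$. We fix $W_0$ and $B$ independently of $x$.

*The other components.* Let $q$ and $q'$ be the maps from $\mathbb T$ and $\mathbb T'$ to the character torus of $W_0$ induced by inclusion and by $B$. On the germ at $x$, the ratio $q(y)/q'(y')$ is a constant $c_x$. Taking Zariski closures gives $q(V)=c_x\,q'(V')$.

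The hypersurface $q(V)$ has finite stabilizer, and there are finitely many possible $V'$. So $c_x$ takes only finitely many values as $x$ varies.

Fix $h\in W_0$ and put $\delta=h-A^{-1}Bh\in\hat H$. Its $p$-component is zero, and $c_x(h)=x(\delta)$. Let $U$ be the smooth locus of the reduction of $V$. By Hensel's lemma every point of $U$ lifts to a point $x$ as above. So the homomorphism
$$\mathbb T(\bar{\mathbb F}_p)\to\bar{\mathbb F}_p^\times,\qquad\bar x\mapsto\bar x(\delta),$$
takes finitely many values on $U$.

The reduction of $V$ is not a coset, so $U\cdot U$ is dense and $U^4$ is the whole torus. The homomorphism therefore has finite image. Its domain is divisible, so it is trivial. Hence $\delta=0$, and $A(W_0)\subset H'$. The lemma follows because $\hat H'/H'$ is torsion-free. ∎

## 7. Proof of Theorem A

The group $G$ is hyperbolic by Brinkmann's theorem, and so is $G'$ [HK, Theorem C]. For a finite-index subgroup $G_1\le G$, write $G_1'\le G'$ for the corresponding subgroup.

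Call a non-zero rational cohomology class *fibred* if its kernel is finitely generated. The kernel is then free [GMSW]. We use three further results.

- **(F1)** Fibred classes form an open set [BNS]. An RFRS free-by-cyclic group has a finite-index subgroup on which each of its classes restricts to a limit of fibred classes [Ki, Theorem 5.2, with Sikorav's theorem].
- **(F2)** Every fibration of every finite-index subgroup of $G$ has fully irreducible atoroidal monodromy [Mu].
- **(F3)** A fully irreducible atoroidal automorphism acts loxodromically on the $\mathcal Z$-factor graph [GH]. The vertices of this graph are the splittings over trivial or cyclic groups, and two splittings with a common non-trivial elliptic element are adjacent.

### Periodic orbits

Let $\chi:G\to\mathbb Z$ be a fibration, with monodromy represented by a graph map $f$. The lifted cellular chain map is given by matrices $M_0,M_1$ with entries in $\mathbb Z[\chi^{-1}(1)]$. Define integers $i(g)$ by
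$$\operatorname{tr}M_0^n-\operatorname{tr}M_1^n=\sum_{\chi(g)=n}i(g)\,(g)\qquad(n\ge1),$$
where the sum is over conjugacy classes $(g)$. Then $i(g)$ is the total index of the fixed points of $f^n$ whose closed orbit represents $(g)$, and it does not depend on $f$ [Ji].

Call $g$ *essential* if $i(g)\ne0$. Let $\mathcal C\subset H_1(G;\mathbb R)$ be the closed convex cone generated by the essential elements. Call a cohomology class *mixed* if it takes both signs on $\mathcal C$.

**Lemma 11.** *The cone $\mathcal C$ has non-empty interior, and every rational ray in its interior contains the class of an essential element. Mixed classes restrict to mixed classes on finite-index subgroups.*

*Proof.* Take $f$ to be an expanding irreducible train track map. Its local Whitehead graphs are connected [BH, BFH1]. Let $\mathcal D$ be its transition digraph, which is strongly connected. There is a natural map $\pi_1\mathcal D\to G$ taking directed circuits to closed orbits.

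This map is onto. The associated $G$-cover of $\mathcal D$ has vertices $(\tilde e,n)$, with an arrow $(\tilde e,n)\to(\tilde e',n+1)$ whenever $\tilde f(\tilde e)\supset\tilde e'$. Two edges at the same level that form a taken turn have a common ancestor. So the connectivity of the Whitehead graphs makes the cover connected.

Hence the directed circuits generate a cone with non-empty interior. Each rational interior ray comes from a strictly positive integral circulation $c$ on $\mathcal D$.

Such a ray contains infinitely many primitive directed circuits. Indeed, let $a$ be a simple directed circuit, and let $b$ be an Euler circuit for $2c-a$ with the same basepoint. They do not commute, so the circuits $a^nb^n$ with $n\ge2$ are not proper powers.

Only finitely many primitive circuits give orbits through a vertex or through an endpoint of an indivisible periodic Nielsen path, because there are finitely many such paths [BFH2, Lemma 4.2.5]. Any other primitive circuit, of length $n$, gives $n$ fixed points of $f^n$. Each is alone in its Nielsen class, and all have the same index $\pm1$. The corresponding element is therefore essential.

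Every closed orbit has a power represented by a directed circuit, so the cone just described is $\mathcal C$. Finally, the train track map lifts to every finite cover of the mapping torus, and closed orbits have elevations. This gives the last assertion. ∎

The group $G$ has finite-index subgroups with $b_1\ge2$, since it is virtually special and non-elementary hyperbolic. Such subgroups have mixed classes, and being mixed is an open condition. By (F1), **every finite-index subgroup of $G$ contains one that has a mixed fibred class**.

### Integral homology

**Proposition 12.** *For every finite-index $G_1\le G$, the map $\alpha$ carries $H_1(G_1;\mathbb Z)/\text{torsion}$ onto $H_1(G_1';\mathbb Z)/\text{torsion}$.*

*Proof.* Call these lattices $H$ and $H'$, and let $A:\hat H\to\hat H'$ be the induced isomorphism. It suffices to show that $A$ takes a set spanning $H\otimes\mathbb Q$ into $H'$. This property passes from a finite-index subgroup to the whole group. So we may rename the subgroup $G$ and assume that it has a mixed fibred class $\psi_0$.

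The kernel of $\psi_0$ meets the interior of $\mathcal C$. For rational $h$ near a point of this intersection, the class $\psi_0-\frac{\psi_0(h)}{\chi(h)}\chi$ is fibred and kills $h$. By Lemma 11, $H\otimes\mathbb Q$ is therefore spanned by classes $h$ such that:

- $h$ is the class of an essential element;
- some fibred class $\psi$ kills $h$;
- $h$ is not parallel to any of the finitely many periodic vertex orbits of $f$.

We show that $Ah\in H'$ for each such $h$.

For a representation $\rho$ of $G$ over $\bar{\mathbb Q}$ with finite image, put
$$\Delta_j=\det\bigl(1-(\rho\otimes\mathrm{ab})(M_j)\bigr)\in\bar{\mathbb Q}[H].$$
As formal series in positive $\chi$-degree,
$$\log\Delta_1-\log\Delta_0=\sum_{(g)}\frac{i(g)\operatorname{tr}\rho(g)}{\chi(g)}\,\mathrm{ab}(g).$$
By (S1) and the linear independence of characters, we can choose $\rho$ so that the coefficient of $h$ is non-zero.

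The polynomial $\Delta_0$ is a product of polynomials in single monomials, one for each periodic vertex orbit. So it does not contribute to this coefficient. Factor $\Delta_1$ into irreducibles of the form $1+(\text{terms of positive degree})$. Some factor $P$ then has $h\in W(P)$, and $P$ does not divide $\Delta_0$.

The chain complex of the mapping torus is the mapping cone of $1-M$. Hence $H_1(G;\rho\otimes x)\ne0$ whenever $\Delta_1(x)=0\ne\Delta_0(x)$. By semicontinuity, this homology is non-zero on all of $\{P=0\}$.

If $\dim W(P)=1$, then $\{P=0\}$ is invariant under the one-parameter subgroup $s^\psi$, where we take $\psi$ integral. But $\ker\psi$ is finitely generated, so the Wang sequence gives $H_1(G;\rho\otimes xs^\psi)=0$ for all but finitely many $s$. Hence $\dim W(P)\ge2$.

Put $\rho'=\rho\circ\alpha^{-1}$. Since $G'$ fibres, the characters $x'$ with $H_1(G';\rho'\otimes x')\ne0$ lie in some hypersurface $\{P'=0\}$.

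If $x$ has $p$-adic unit coordinates, then $\rho\otimes x$ extends continuously to $\hat G$, and so does every 1-cocycle with values in the dual representation. Therefore
$$\dim H_1(G;\rho\otimes x)=\dim H_1(G';\rho'\otimes x').$$
Lemma 10 now gives $Ah\in H'$. ∎

### Conclusion

**Lemma 13.** *A non-abelian group $\Gamma$ as in §2 is its own normalizer in $\hat\Gamma$.*

*Proof.* Let $h$ normalize $\Gamma$, and let $C,C'$ be non-conjugate maximal cyclic subgroups. By (S1) and (S3), $h\in\Gamma\bar C\cap\Gamma\bar C'$. We may assume $h\in\bar C$. Write $h=\gamma c'$ with $\gamma\in\Gamma$ and $c'\in\bar C'$. Then $\gamma\in\bar C\bar C'\cap\Gamma=CC'$, by (S2). Since $\bar C\cap\bar C'=1$, we get $h\in C$. ∎

It suffices to prove Theorem A for a finite-index subgroup. Indeed, we may then assume that $\alpha(G_1)=G_1'$ with $G_1$ normal in $G$. For $g\in G$, write $\alpha(g)=hg'$ with $h\in\bar G_1'$ and $g'\in G'$. Then $h$ normalizes $G_1'$, so $h\in G_1'$. Hence $\alpha(G)\subset G'$, and comparing indices gives equality.

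Proposition 12 identifies the rational cohomology of corresponding finite-index subgroups. Apply (F1) on the $G'$ side and openness on the $G$ side. This shows that every fibred class is virtually a limit of classes fibred on both sides.

By (F2), we may therefore pass to a finite-index subgroup and assume that $\chi$ is fibred on both sides. Passing to a further subgroup, we may also assume that some primitive class $\psi$ is mixed with respect to $\chi$ and fibred on both sides. Let $E\le G$ and $E'\le G'$ be its kernels, so that $\alpha(\hat E)=\hat E'$. By Lemma 11, $E$ contains an element $g$ that is essential for $\chi$.

We claim that $\alpha(g)$ is conjugate to an element of $G'$. Put $n=\chi(g)$. Let $\rho$ be a complex representation with finite image, and put $K=\ker\chi\cap\ker\rho$. The Hopf trace formula gives
$$\sum_{\chi(\gamma)=n}i(\gamma)\operatorname{tr}\rho(\gamma)=\frac1{[\ker\chi:K]}\sum_{\gamma\in\chi^{-1}(n)/K}\operatorname{tr}\rho(\gamma)\,\bigl(1-\operatorname{tr}(\gamma\mid H_1(K;\mathbb Z))\bigr).$$
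The right side is preserved by $\alpha$, because $H_1(K;\mathbb Z)\otimes\hat{\mathbb Z}$ is the abelianization of $\bar K$. So the finite sums $\sum_{\chi(\gamma)=n} i(\gamma)(\gamma)$ for $G$ and for $G'$ have the same image in every finite quotient.

By (S1), every sufficiently large finite quotient separates the essential classes of $G$ of degree $n$. In such a quotient, $\alpha(g)$ is conjugate to one of the finitely many essential classes of $G'$ of degree $n$. Compactness proves the claim.

After a conjugation we may thus assume $\alpha(g)\in G'$, and then $\alpha(g)\in E'$. Choose $s\in G$ and $s'\in G'$ with $\psi(s)=\psi(s')=1$. Since $\alpha(s)\in\hat E's'$, each $\alpha(s^jgs^{-j})$ is conjugate in $\hat E'$ to an element of $E'$.

For large $j$, the elements $g$ and $s^jgs^{-j}$ define a rigid pair in $E$. To see this, note that $E$ has rank at least three, so we need only exclude splittings. Suppose $g$ is elliptic in some free or cyclic splitting $\Sigma$. A splitting in which both elements are elliptic would give $d(\Sigma,s^j\Sigma)\le2$ in the $\mathcal Z$-factor graph. By (F2) and (F3), this is impossible for large $j$.

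Theorem B now lets us conjugate so that $\alpha(E)=E'$. The element $\alpha(s)s'^{-1}\in\hat E'$ normalizes $E'$, so it lies in $E'$ by Lemma 13. Thus $\alpha(G)=G'$.

This proves the main assertion, statement (1), and surjectivity in (2). Injectivity in (2) is Lemma 13. For (3), a conjugacy in $\mathrm{Out}(\hat F)$ gives an isomorphism of the completed mapping tori that commutes with their projections to $\hat{\mathbb Z}$. The resulting discrete isomorphism commutes with the projections to $\mathbb Z$, so it conjugates the monodromies in $\mathrm{Out}(F)$. ∎
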